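\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\mc}{\mathcal}
\newcommand{\fa}{\mathfrak a}
\newcommand{\e}{\varepsilon}
\newtheorem{theo}{{\sc Theorem}}
\newtheorem{cor}{{\sc Corollary}}[section]
\newtheorem{lem}[cor]{{\sc Lemma}}
\newtheorem{prop}[cor]{{\sc Proposition}}
\newtheorem{defn}[cor]{{\sc Definition}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\numberwithin{equation}{section}

\title[Global sup bounds for cusp forms]{Global pointwise bounds for cusp forms on $\GL(3)$ and $\GL(4)$ and for joint eigenfunctions of the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be an arithmetically normalized Hecke--Maass cusp form for $\GL_n(\Z)$, tempered at infinity, with Laplace eigenvalue $\lambda$. On compact sets, Sarnak's bound $\lambda^{n(n-1)/8}$ admits a power saving. On the whole non-compact quotient, such a saving is known to hold for $n=2$ and to fail for $n\geq5$. In Theorem \ref{t:global} we treat the two remaining cases: $\|\phi\|_\infty\ll\lambda^{n(n-1)/8-\delta}$ for $n=3$ and, when the spectral parameter is regular, for $n=4$.

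High in the cusp, $\phi$ is governed by a joint eigenfunction of the quantum Toda lattice, the Whittaker function. Theorem \ref{t:whit} shows, for all $n\geq4$ and regular parameters, that the growth exponent of this function in $\lambda$ exceeds the Brumley--Templier exponent $n(n-1)(n-2)/24$ by at least $\lfloor n/2\rfloor/12$ and by less than $\lfloor n/2\rfloor/4$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mc H_n=\mathrm{PGL}_n(\R)/\mathrm{PO}(n)$, $\Gamma=\GL_n(\Z)$, and let $\phi$ be a Hecke--Maass cusp form on $X_n=\Gamma\backslash\mc H_n$ with Laplace eigenvalue $\lambda$. Thus $\phi$ is a joint eigenfunction of the invariant differential operators and of the Hecke operators. We take $\phi$ to be tempered at infinity, so that its spectral parameter $\mu$ lies in $\fa=\{x\in\R^n:\sum x_j=0\}$. Put
$$T=1+|\mu|\asymp\lambda^{1/2},\qquad N=\tfrac12n(n-1).$$

Points of $\mc H_n$ are written $z=ua$, where $u$ is in the upper triangular unipotent group $U$ and $a$ is positive diagonal modulo scalars. The coordinates of $a$ are $y_i=a_i/a_{i+1}$, $1\leq i\leq n-1$, and we set
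$$\Theta(y)=\prod_iy_i^{i(n-i)},\qquad d_+(y)=\prod_iy_i^{i},\qquad d_-(y)=\prod_iy_i^{n-i}.$$
Let $W_\mu(y)$ be the spherical Whittaker function with parameter $\mu$, normalized by
\begin{equation}\label{e:norm}
\int|W_\mu|^2\,\Theta^{-1}d_+\,d^\times y=1,\qquad d^\times y=\prod_i dy_i/y_i.
\end{equation}
Up to a factor whose modulus depends only on $n$, this is the Jacquet--Whittaker function of \cite{BT,BHM19}. As in \cite{BHM19}, $\phi$ is \emph{arithmetically normalized} if its first Fourier coefficient is $W_\mu$. Rankin--Selberg theory and \cite[Theorem 2]{Li} then give
\begin{equation}\label{e:L2}
\|\phi\|_{L^2}^2=c_nL(1,\phi,\Ad)\ll\lambda^\e .
\end{equation}

On a compact set $\Omega\subset X_n$, Sarnak \cite{Sa} proved that $|\phi|\ll_\Omega\lambda^{n(n-1)/8}\|\phi\|_{L^2}$. Blomer and Maga \cite{BM} improved this to
\begin{equation}\label{e:BM}
\sup_\Omega|\phi|\ll_\Omega\lambda^{\frac{n(n-1)}8-\delta_n}\|\phi\|_{L^2},\qquad\delta_n>0 .
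\end{equation}
We study two problems: (i) the global sup-norm problem, which asks for a saving as in \eqref{e:BM} on all of $X_n$, and (ii) the size of $W_\mu$.

\subsection{Supremum estimates for cusp forms}

\begin{defn}
Fix $\e_0>0$. We call $\mu$ \emph{regular} if $|\mu_j-\mu_k|\geq\e_0T$ for all $j\neq k$.
\end{defn}

Whenever regularity is assumed, implied constants may depend on $\e_0$. They may always depend on $n$, on an arbitrarily small $\e>0$ and on an arbitrarily large $A$.

\begin{theo}\label{t:global}
There is an absolute constant $\delta>0$ with the following property. Let $\phi$ be an arithmetically normalized Hecke--Maass cusp form on $X_n$, tempered at infinity. Then
$$\|\phi\|_{L^\infty(X_n)}\ll\begin{cases}\lambda^{3/4-\delta},&n=3,\\ \lambda^{3/2-\delta},&n=4\text{ and }\mu\text{ regular}.\end{cases}$$
\end{theo}

\begin{rem}
\begin{enumerate}[(i)]
\item Together with the results of \cite{IS,BT} recalled below, this shows that for arithmetically normalized forms with regular parameter, \emph{Sarnak's bound can be improved by a power on all of $X_n$ if and only if $n\leq4$}.
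\item For $L^2$-normalized forms the bound acquires the factor $L(1,\phi,\Ad)^{-1/2}$, exactly as in \cite{BHM19}. This factor is $O(\lambda^\e)$ under the generalized Riemann hypothesis, and unconditionally for self-dual forms on $X_3$ \cite{RW}. Some lower bound for $L(1,\phi,\Ad)$ is needed in that normalization, since $\|\phi\|_\infty/\|\phi\|_2\gg L(1,\phi,\Ad)^{-1/2}\|W_\mu\|_\infty$.
\item We do not compute $\delta$, and we do not treat parameters near the walls when $n=4$.
\end{enumerate}
\end{rem}

\subsection{Comparison with previous $L^\infty$ estimates}
For $n=2$, Iwaniec and Sarnak \cite{IS} proved the global bound $\lambda^{5/24+\e}$, which beats $\lambda^{1/4}$. In the other direction, Brumley and Templier \cite{BT} showed that for regular $\mu$
\begin{equation}\label{e:BT}
\|\phi\|_\infty\gg\lambda^{\frac{n(n-1)(n-2)}{24}-\e}\|\phi\|_2 .
\end{equation}
This rules out a global power saving for $n\geq5$.

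For $n=3$ and $n=4$ even Sarnak's exponents, $3/4$ and $3/2$, had not been reached globally. On $X_3$ the first global bound was $\lambda^{5/2+\e}$ \cite{BT}. Blomer, Harcos and Maga \cite{BHM19} lowered it to $\lambda^{39/40+\e}$, under the same hypotheses as ours. For general $n$ they proved a bound for $L^2$-normalized forms with exponent of size $n^3/16$ \cite{BHM20}, whose quadratic term was recently improved by Felber and T\'oth \cite{FT}.

Our approach comes from the work of Galkowski and Toth \cite{GT} on quantum completely integrable (QCI) systems. They obtain polynomial gains without any long time dynamics: each commuting integral supplies a further evolution, followed for a bounded time, and a Morse condition turns that evolution into decay. We use this principle twice. At intermediate heights it is applied to the invariant operators on $\mc H_n$, where it gives enough decay to sum a pre-trace inequality like that of \cite{BHM19} over the commutator subgroup of $U(\Z)$. At the top of the cusp it is applied to the Toda lattice. Low in the cusp we use \eqref{e:BM}, after showing with Hecke operators that its dependence on $\Omega$ is automatically polynomial.

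\subsection{Estimates for Whittaker functions}
Write
$$c(n)=\tfrac1{12}n(n-1)(n-2),\qquad m=\lfloor n/2\rfloor .$$
The estimate \eqref{e:BT} comes from the lower bound $\|W_\mu\|_\infty\gg T^{c(n)}$ of \cite{BT}, where the role of the Toda lattice and of its caustics was identified. For $n=3$ and self-dual $\mu$, that paper improves the lower bound to $T^{3/4}$. Upper bounds are proved in \cite{BHM19,BHM20,FT}, and Felber and T\'oth expect the optimal exponent for $n\geq4$ to lie strictly between the known bounds. We show that $c(n)$ is indeed not optimal, but that it is correct up to a term linear in $n$.

\begin{theo}\label{t:whit}
For $n\geq4$ there is $\eta_n>0$ such that for all $\mu\in\fa$ and all $y$,
\begin{equation}\label{e:upper}
|W_\mu(y)|\ll T^{c(n)+\frac m2-\eta_n}\,(1+|y|/T)^{-A}.
\end{equation}
For $n\geq2$ and regular $\mu$,
\begin{equation}\label{e:lower}
\|W_\mu\|_\infty\gg T^{c(n)+\frac m6}.
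\end{equation}
\end{theo}

We do not determine the exact exponent. For $n=4$ we have $c(n)+m/2=N/2$, so the gain $\eta_4$ is just what Theorem \ref{t:global} requires. The results of \cite{GT} cannot be quoted here, because we need bounds at turning points and uniformity as the Toda couplings tend to zero.

A Fourier coefficient is an average of $\phi$. Hence \eqref{e:lower} and \eqref{e:L2} improve \eqref{e:BT}:

\begin{cor}\label{c:lower}
If $\mu$ is regular, then $\|\phi\|_\infty\gg\lambda^{\frac{n(n-1)(n-2)}{24}+\frac m{12}-\e}\|\phi\|_2$.
\end{cor}

\section{Global sup bounds for cusp forms: proof of Theorem \ref{t:global}}

In this section we use \eqref{e:upper} and Lemma \ref{l:moments}. Both are proved in Section \ref{s:toda}, which does not depend on the present one. The form $\phi$ is arithmetically normalized. The Siegel set
$$\mathfrak S=\{ua:\ |u_{jk}|\leq\tfrac12\ (j<k),\ \ y_i\geq\tfrac{\sqrt3}2\}$$
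maps onto $X_n$, and we write $Y=\max_iy_i$. For a unipotent group $V$, let $\phi^V(z)$ be the average of $\phi(vz)$ over $V(\Z)\backslash V$. Put $U'=[U,U]$.

\subsection{Fourier coefficients and mass in the cusp}
We recall three facts from \cite[Chapters 9 and 12]{Go}. First, if $A(\ell)$ are the Hecke eigenvalues and $\ell y=(\ell_iy_i)_i$, then
\begin{equation}\label{e:fourier}
|\phi^{U'}(ua)|\leq2^{n-1}\sum_{\ell\in\mathbb N^{n-1}}|A(\ell)|\,\Theta(\ell)^{-1/2}|W_\mu(\ell y)|.
\end{equation}
Second, for $s>1$ and either sign,
$$\mc D(s):=\sum_\ell|A(\ell)|^2d_\pm(\ell)^{-s}=L(s,\phi\times\tilde\phi)/\zeta(ns).$$
By \cite[Theorem 2]{Li}, $\mc D(1+\e)\ll T^\e$. Third, let $E(z,s)$ be the Eisenstein series obtained by summing $d_+^s$ over the cosets in $\Gamma$ of the parabolic subgroup of type $(n-1,1)$. Then
\begin{equation}\label{e:RS}
\int_{X_n}|\phi|^2E(\cdot,s)=c_n'\,\mc D(s)\int|W_\mu|^2\,\Theta^{-1}d_+^s\,d^\times y .
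\end{equation}

\begin{lem}\label{l:mass}
Fix $C\geq1$. For $y_i\geq\sqrt3/2$, let $\mc B(y)\subset U(\Z)\backslash\mc H_n$ be the set of points with coordinates $y_i'\in[y_i/C,Cy_i]$. Then
$$\int_{\mc B(y)}|\phi|^2\ll_C\frac{T^\e}{\max(d_+(y),d_-(y))}.$$
\end{lem}

\begin{proof}
The sets $\mc B(y)$ lie in a fixed Siegel set, so they cover $X_n$ with bounded multiplicity \cite{Bo}. On $\mc B(y)$ we have $E(\cdot,1+\e)\gg d_+(y)$. By Lemma \ref{l:moments}, the right side of \eqref{e:RS} at $s=1+\e$ is $O(T^{(N+1)\e})$. This gives the bound with $d_+$. The bound with $d_-$ is the same statement for the dual form, because duality reverses the order of the $y_i$.
\end{proof}

\subsection{Location of the maximum}
Cusp forms vanish at infinity, so $|\phi|$ attains its maximum. The next lemma is a quantitative form of the classical proof of their decay.

\begin{lem}\label{l:max}
There is $C_0=C_0(n)$ such that if $|\phi|$ is maximal at $z=ua\in\mathfrak S$, then $Y\leq C_0T$. If moreover $\min_iy_iy_{i+1}\geq C_0T$, then $\|\phi\|_\infty\leq2|\phi^{U'}(z)|$.
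\end{lem}

\begin{proof}
The interior gradient estimate on balls of radius $1/T$ in $\mc H_n$ gives $\|\nabla\phi\|_\infty\ll T\|\phi\|_\infty$. Let $V$ be the unipotent radical of type $(i,n-i)$ and $Z=y_i$, or let $V=U'$ and $Z=\min_iy_iy_{i+1}$. The bounded matrix $u$ normalizes $V$, and conjugation by $a^{-1}$ multiplies the off-diagonal entries of $V$ by $O(1/Z)$. So $d(vz,z)\ll1/Z$ for $v$ in a bounded fundamental domain of $V(\Z)\backslash V$, and
$$|\phi(z)-\phi^V(z)|\ll(T/Z)\,\|\phi\|_\infty .$$
In the first case $\phi^V=0$ by cuspidality. Both assertions follow.
\end{proof}

\subsection{The joint propagator at intermediate heights}
Fix a permutation invariant function $F\geq0$ on $\fa$ with $F(0)=1$ and $\hat F\in C_c^\infty$. Let $f$ be the point-pair invariant on $\mc H_n$ with spherical transform
$$\tilde f(\nu)=\sum_{w\in S_n}\sum_\pm F(\nu\pm w\mu).$$
Its operator is an average of joint propagators over a bounded set of times. By the Paley--Wiener theorem \cite[Chapter IV]{He}, $f$ is supported in a ball of fixed radius $R_0$. Also $\tilde f(\mu)\geq1$. With $f_2=f*f^*$, spherical inversion reads
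\begin{equation}\label{e:inv}
f_2(g)=\int_{\fa}\tilde f(\nu)^2\,\omega_\nu(g)\,\beta(\nu)\,d\nu,\qquad0\leq\beta(\nu)\ll(1+|\nu|)^N,
\end{equation}
where $\omega_\nu$ is the spherical function and $|\omega_\nu|\leq1$.

\begin{lem}\label{l:kernel}
Under the hypotheses of Theorem \ref{t:global}, for $v\in U'$,
$$|f_2(v)|\ll\begin{cases}T^3(1+T|v_{13}|)^{-1},&n=3,\\ T^6(1+T|v_{13}|)^{-3/4}(1+T|v_{24}|)^{-3/4}(1+T|v_{14}|)^{-1},&n=4.\end{cases}$$
\end{lem}

\begin{proof}
We may assume that $v$ is bounded. Let $H\in\fa$ be its Cartan projection.

Suppose $n=3$. Then $H=sH_0$, with $H_0=\mathrm{diag}(1,0,-1)$ and $s\asymp|v_{13}|$. We argue as in \cite{BP}. Duistermaat's formula \cite{Du} states that
$$\omega_\nu(e^H)=\int_{\mathrm{SO}(3)}e^{i\operatorname{tr}(\nu\,k^{-1}Hk)}\,b(k^{-1}Hk)\,dk$$
with $b$ smooth and independent of $\nu$. Consider the phase $\operatorname{tr}(\nu k^{-1}H_0k)$ for $|\nu|=1$. At a critical point, $\nu$ and $H'=k^{-1}H_0k$ commute. In a common eigenbasis the Hessian is diagonal, with entries $-2(\nu_i-\nu_j)(H_i'-H_j')$, $i<j$. At least two of these are non-zero. Stationary phase in two variables, with a partition of unity on the compact set of pairs $(\nu,k)$, gives $\omega_\nu(e^H)\ll(1+s|\nu|)^{-1}$ for all $\nu\in\fa$. Insert this in \eqref{e:inv}.

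Suppose $n=4$. Marshall \cite[Theorem 1.3]{Ma} proves that
$$\omega_\nu(e^H)\ll\prod_{j<k}(1+T|H_j-H_k|)^{-1/2}$$
for bounded $H$ and for $\nu/T$ in a compact set that avoids the walls. Those $\nu$ at distance more than $\e_0T/4$ from all $\pm w\mu$ contribute $O(T^{-A})$ to \eqref{e:inv}. Hence $f_2(v)$ is bounded by $T^6$ times this product. Now
$$v=\begin{pmatrix}I&B\\0&I\end{pmatrix},\qquad B=\begin{pmatrix}v_{13}&v_{14}\\0&v_{24}\end{pmatrix},\qquad H=(s_1,s_2,-s_2,-s_1),$$
where $2\sinh s_j=\sigma_j$ and $\sigma_1\geq\sigma_2$ are the singular values of $B$. The product is therefore $\ll(1+Ts_1)^{-3/2}(1+T(s_1-s_2))^{-1}$. Finally, $s_1\gg|v_{13}|+|v_{24}|$, and $s_1-s_2\gg|v_{14}|$ because
$(\sigma_1-\sigma_2)^2=v_{14}^2+(|v_{13}|-|v_{24}|)^2$.
\end{proof}

\begin{prop}\label{p:middle}
Under the hypotheses of Theorem \ref{t:global}, let $z\in\mathfrak S$ satisfy $Y\leq C_0T$ and $\min_iy_iy_{i+1}\leq C_0T$. Then $|\phi(z)|^2\ll T^{N+\e}\,Y^{-1/2}$.
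\end{prop}

\begin{proof}
Let $\Gamma'=U'(\Z)$ and $K(w)=\sum_{\gamma\in\Gamma'}f(z^{-1}\gamma w)$. Unfolding gives
$$\tilde f(\mu)\phi(z)=\int_{\Gamma'\backslash\mc H_n}K\phi,\qquad\int_{\Gamma'\backslash\mc H_n}|K|^2=\sum_{\gamma\in\Gamma'}f_2(z^{-1}\gamma z)=:\Sigma .$$
The support of $K$ lies in $\Gamma'B(z,R_0)$. On this set the diagonal coordinates are comparable to the $y_i$, and the entry $(i,i+1)$ of the unipotent part is $O(y_i)$. These entries are additive and identify $\Gamma'\backslash U(\Z)$ with $\Z^{n-1}$. So the support of $K$ covers $\mc B(y)$ at most $O(y_1\cdots y_{n-1})$ times. By Cauchy--Schwarz and Lemma \ref{l:mass},
\begin{equation}\label{e:CS}
|\phi(z)|^2\ll T^\e\,\frac{y_1\cdots y_{n-1}}{\max(d_+(y),d_-(y))}\,\Sigma .
\end{equation}
Only those $\gamma$ for which $v=z^{-1}\gamma z\in U'$ is bounded contribute to $\Sigma$.

For $n=3$ we have $v_{13}=\gamma_{13}/(y_1y_2)$. By Lemma \ref{l:kernel},
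$$\Sigma\ll T^{3+\e}(1+y_1y_2/T)\ll T^{3+\e},$$
and \eqref{e:CS} gives $|\phi(z)|^2\ll T^{3+\e}/Y$.

For $n=4$ put $Z_1=y_1y_2$, $Z_2=y_2y_3$ and $Z_3=y_1y_2y_3$. Then
$$v_{13}=\frac{\gamma_{13}}{Z_1},\qquad v_{24}=\frac{\gamma_{24}}{Z_2},\qquad v_{14}=\frac{\gamma_{14}+\gamma_{13}u_{34}-u_{12}\gamma_{24}}{Z_3}.$$
Summing first over $\gamma_{14}$, we get $\Sigma\ll T^{6+\e}Z_1Z_2Z_3\,\Xi$, where
$$\Xi=(Z_1^{-1}+T^{-3/4})(Z_2^{-1}+T^{-3/4})(Z_3^{-1}+T^{-1}).$$
These bounds are symmetric in $y_1$ and $y_3$, so assume $y_1\geq y_3$. Then $1\ll Z_2\leq Z_1$ and $Z_2\ll T$. Moreover, both $Z_3$ and $T$ are $\gg\max(Z_2,Y)$. Hence
$$\Xi\ll Z_2^{-3/2}\max(Z_2,Y)^{-1}\leq Z_2^{-2}\,Y^{-1/2}.$$
Since $y_1y_2y_3\,Z_1Z_2Z_3/d_-(y)=Z_2^2$, the claim follows from \eqref{e:CS}.
\end{proof}

\subsection{The top of the cusp}

\begin{prop}\label{p:top}
Let $z\in\mathfrak S$ satisfy $Y\leq C_0T\leq\min_iy_iy_{i+1}$. Then $\phi^{U'}(z)\ll T^{5/4+\e}$ if $n=3$, and $\phi^{U'}(z)\ll T^{3-\eta_4+\e}$ if $n=4$.
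\end{prop}

\begin{proof}
For $n=3$, \cite[Lemma 2]{BHM19} states that $W_\mu(y)\ll T^\e(y_1y_2)^{1/2}(1+|y|/T)^{-A}$. By symmetry assume $y_1\geq y_2$, so that $y_1\gg T^{1/2}$. Apply Cauchy--Schwarz in \eqref{e:fourier} with the weight $d_-(\ell)^{1+\e}=(\ell_1^2\ell_2)^{1+\e}$. After renaming $\e$, this gives
$$|\phi^{U'}(z)|^2\ll T^\e y_1y_2\sum_\ell\ell_1^{1+\e}\ell_2^\e(1+|\ell y|/T)^{-A}\ll\frac{T^{3+\e}}{y_1}\ll T^{5/2+\e}.$$

For $n=4$ we have $(d_+d_-)^{1/2}(\ell)=(\ell_1\ell_2\ell_3)^2$. By Cauchy--Schwarz,
$$\sum_\ell|A(\ell)|^2(\ell_1\ell_2\ell_3)^{-2-2\e}\leq\mc D(1+\e)\ll T^\e .$$
Since $\Theta(\ell)=\ell_1^3\ell_2^4\ell_3^3$, \eqref{e:fourier} and \eqref{e:upper} yield
$$|\phi^{U'}(z)|^2\ll T^{6-2\eta_4+\e}\sum_\ell\frac{(\ell_1\ell_2\ell_3)^{2\e}}{\ell_1\ell_2^2\ell_3}(1+|\ell|/T)^{-A}\ll T^{6-2\eta_4+5\e}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{t:global}}
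\begin{proof}
We need a power saving over $T^{N/2}$. Let $|\phi|$ be maximal at $z\in\mathfrak S$, so that $Y\leq C_0T$ by Lemma \ref{l:max}. If $\min_iy_iy_{i+1}\geq C_0T$, that lemma and Proposition \ref{p:top} give the saving.

Otherwise Proposition \ref{p:middle} applies. By Proposition \ref{p:hecke} in the Appendix, we also have $|\phi(z)|\ll Y^{\kappa}\sup_\Omega|\phi|$, with $\kappa$ and the compact set $\Omega$ depending only on $n$. Using \eqref{e:BM} and \eqref{e:L2},
$$\|\phi\|_\infty\ll T^{\frac N2+\e}\min\big(Y^{-1/4},\,Y^{\kappa}T^{-2\delta_n}\big)\leq T^{\frac N2-\frac{2\delta_n}{4\kappa+1}+\e}.\qedhere$$
\end{proof}

\section{Joint eigenfunctions of the Toda lattice: proof of Theorem \ref{t:whit}}\label{s:toda}

\subsection{The quantum Toda lattice}
Let $J$ be the symmetric tridiagonal matrix with diagonal entries $\xi_1,\dots,\xi_n$ and off-diagonal entries $\sqrt{q_1},\dots,\sqrt{q_{n-1}}$. Define polynomials $e_k(\xi,q)$ by
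$$\chi_J(\zeta)=\det(\zeta-J)=\sum_k(-1)^ke_k\,\zeta^{n-k}.$$
Write $y_i=e^{x_i-x_{i+1}}$ and $\Psi=\Theta^{-1/2}W_\mu$. We view $\Psi$ as a function on $\fa$, or as a function on $\R^n$ that is constant in the direction $(1,\dots,1)$.

For $h>0$ put $q_i=(2\pi hy_i)^2$, and let $E_k$ be the $k$-th elementary symmetric function of $h\mu$. No monomial of $e_k$ contains $q_i$ together with $\xi_i$ or $\xi_{i+1}$. Hence $P_k=e_k(hD_x,q)-E_k$ is unambiguous and formally self-adjoint. By Kostant's theorem \cite{Ko}, in the explicit form given in \cite{KL}, these operators form a QCI system and
\begin{equation}\label{e:toda}
P_k\Psi=0,\qquad k=1,\dots,n .
\end{equation}
(The convention for the sign of $\mu$ plays no role below.) In particular,
\begin{equation}\label{e:casimir}
(-\Delta+8\pi^2|y|^2)\Psi=|\mu|^2\Psi .
\end{equation}

By uniqueness of Whittaker functions, reversing the order of the $y_i$ and conjugating multiplies $W_\mu$ by a constant. This operation is an involution, so the constant has modulus one. Thus \eqref{e:norm} also holds with $d_-$ in place of $d_+$.

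\subsection{Decay in the forbidden region}

\begin{lem}\label{l:moments}
We have $\int(1+|y|/T)^A|\Psi|^2d_\pm\,d^\times y\ll1$. If $\mu$ is regular, there is $R=R(n,\e_0)$ such that the box $R^{-1}\leq y_i/T\leq R$ has mass $\gg1$ for the measure $|\Psi|^2d_+\,d^\times y$.
\end{lem}

\begin{proof}
For real $g\in C_c^\infty(\fa)$, \eqref{e:casimir} gives Agmon's identity
$$\int|\nabla(g\Psi)|^2+(8\pi^2|y|^2-|\mu|^2)|g\Psi|^2=\int|\nabla g|^2|\Psi|^2 .$$
Let $L$ be linear with $e^L\Psi\in L^2$. Taking $g$ to be $e^L$ times wider and wider cutoffs, we find
$$8\pi^2\int|y|^2|e^L\Psi|^2\leq(|\mu|^2+|\nabla L|^2)\int|e^L\Psi|^2 .$$
Start from $e^{2L}=d_\pm$ and repeatedly replace $e^L$ by $y_ie^L$. This proves the first claim.

For the second we use Stade's formula \cite{St}, as in \cite{BT}. It gives
$$\int|\Psi|^2d_+^2\,d^\times y=C_n\prod_{j\neq k}\frac{\Gamma\big(1+\frac i2(\mu_j-\mu_k)\big)}{\Gamma\big(\frac12+\frac i2(\mu_j-\mu_k)\big)}\asymp T^N .$$
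So $d_+(y/T)$ has mean $\asymp1$ for the probability measure $|\Psi|^2d_+\,d^\times y$. Outside the box, $d_+(y/T)\leq R^{-1}(1+|y|/T)^{N+1}$. By the first claim this region contributes $O(1/R)$ to the mean, and it suffices to take $R$ large.
\end{proof}

\subsection{Commuting integrals as evolution equations}
Let $r=n-m=\lceil n/2\rceil$. Treating the $E_k$ as indeterminates for the moment, let $\mc I\subset\R[\xi,q,E]$ be the ideal generated by the $e_k-E_k$.

Hochstadt \cite{Ho} showed that the spectrum and one half of a Jacobi matrix determine the other half. Part (a) below is a polynomial version of this fact. It will turn the first $r$ coordinates into time variables. Part (b) is our substitute for the Morse condition of \cite{GT}.

\begin{lem}\label{l:alg}
\begin{enumerate}[(a)]
\item Put $b_1=1$ and $b_l=q_lq_{l+1}\cdots q_{2l-2}$ for $2\leq l\leq r$. For $1\leq l\leq r$ there is a real polynomial $R_l$ with
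$$b_l\,\xi_l-R_l(\xi_{l+1},\dots,\xi_n,q,E)\in\mc I .$$
\item The ideal $\mc I$ contains a polynomial $G(\xi_n,q,E)$ that is monic in $\xi_n$, of some degree $d=d(n)\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For $l=1$ use $e_1=\sum\xi_j$. Let $l\geq2$. Write $\Pi_j$ for the characteristic polynomial of the block of $J$ on the sites $1,\dots,j$, and $Q_j$ for that of the block on the sites $j+1,\dots,n$. With $Q_n=1$ and $Q_{n+1}=0$,
$$\zeta Q_j=Q_{j-1}+\xi_jQ_j+q_jQ_{j+1},\qquad\chi_J=\Pi_lQ_l-q_l\Pi_{l-1}Q_{l+1}.$$
Given a polynomial $p(\zeta)$, expand its remainder modulo $Q_l$ in the basis $Q_{l+1},\dots,Q_n$, and let $\mc L(p)$ be the coefficient of $Q_{2l-1}$. This makes sense because $l+1\leq2l-1\leq n$. Each $\mc L(\zeta^k)$ is a polynomial in $\xi_{l+1},\dots,\xi_n$ and $q$.

The recursion shows that
$$\mc L(\zeta^kQ_{l+1})=\begin{cases}0,&k<l-2,\\ q_{l+1}\cdots q_{2l-2},&k=l-2,\\ q_{l+1}\cdots q_{2l-2}\,(\xi_{l+1}+\dots+\xi_{2l-1}),&k=l-1 .\end{cases}$$
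Since $\Pi_{l-1}=\zeta^{l-1}-(\xi_1+\dots+\xi_{l-1})\zeta^{l-2}+\cdots$, we obtain
\begin{equation}\label{e:HL}
\mc L(\chi_J)=b_l\,(\xi_1+\dots+\xi_{l-1}-\xi_{l+1}-\dots-\xi_{2l-1}).
\end{equation}
Modulo $\mc I$, we may replace the coefficients $e_k$ of $\chi_J$ by $E_k$ on the left, and $\xi_1+\dots+\xi_{l-1}$ by $E_1-\xi_l-\dots-\xi_n$ on the right. This gives (a).

(b) Give $\xi_j$ degree one and $q_i$ degree two. The $e_k$ and $q_i$ are homogeneous, and their only common complex zero is the origin. So $\R[\xi,q]$ is a finite module over $\R[e,q]$, and $\xi_n$ is integral over that ring.
\end{proof}

\subsection{Proof of the upper bound}
\begin{proof}[Proof of \eqref{e:upper}]
Fix $y$, and put $\tau=T+|y|$ and $h=1/\tau$. Translate the coordinates $x\in\R^n$ so that $y$ corresponds to $x=0$. Then
$$q_i(x)=(2\pi y_i/\tau)^2e^{2(x_i-x_{i+1})}.$$
On any fixed cube, the $E_k$, the $q_i$ and all derivatives of the $q_i$ are uniformly bounded.

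Write $\Psi_\alpha=(hD)^\alpha\Psi$. We use $\mc E$ to denote any finite sum $\sum c_\alpha\Psi_\alpha$ whose coefficients are uniformly b/ounded on fixed cubes. A polynomial in $\mc I$ is a combination of the symbols of the $P_k$. So \eqref{e:toda} and the Leibniz rule give
\begin{equation}\label{e:ideal}
p(hD,q,E)\,\Psi_\alpha=h\,\mc E\qquad\text{for all }p\in\mc I\text{ and all }\alpha,
\end{equation}
with any ordering of the factors in $p$.

\emph{Step 1: restriction to a slice.} Let $S_l=\{x_1=\dots=x_l=0\}$. We claim that for $0\leq l\leq r$, every $\alpha$ and every fixed cube $\mc Q$,
\begin{equation}\label{e:slice}
\int_{S_l\cap\mc Q}|\Psi_\alpha|^2\ll\mc M_l:=\frac{(T/\tau)^A}{d_-(y)\,b_1(0)\cdots b_l(0)} .
\end{equation}
For $l=0$ this follows from Lemma \ref{l:moments} and interior elliptic estimates for \eqref{e:casimir}.

Assume the claim for $l-1$, and set $x''=(x_{l+1},\dots,x_n)$. The ratio $b_l(x)/b_l(0)$ is the exponential of a fixed linear form. Hence Lemma \ref{l:alg}(a) and \eqref{e:ideal} give the evolution equation
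$$\partial_{x_l}\Psi_\alpha=\frac{i}{h\,b_l(0)}\big(\widehat R\,\Psi_\alpha+h\,\mc E\big).$$
Here $\widehat R$ is a semiclassical differential operator in $x''$ alone, with real principal symbol and uniformly smooth coefficients.

Take $0\leq\chi\in C_c^\infty(\R^{n-l})$, and on $S_{l-1}$ put $I(x_l)=\int\chi\,|\Psi_\alpha|^2dx''$. The operator $\chi\widehat R-\widehat R^*\chi$ is $h$ times a semiclassical differential operator with bounded, compactly supported coefficients. Therefore
$$|I'(x_l)|\ll b_l(0)^{-1}\sum_{\alpha'}\int_{\operatorname{supp}\chi}|\Psi_{\alpha'}|^2\,dx'',$$
where the sum is finite. Since $I(0)\leq\int_{-1}^1(I+|I'|)\,dx_l$ and $b_l(0)\ll1$, the claim for $l$ follows.

\emph{Step 2: the remaining $m$ variables.} On $S_r\cong\R^m$, let $w=\chi(x/\sqrt h)\Psi$, where now $\chi\in C_c^\infty(\R^m)$ and $\chi(0)=1$. Put $G_0(\xi_n)=G(\xi_n,q(0),E)$. On the support of $w$ we have $q(x)-q(0)=O(h^{1/2})$, and commutators with the cutoff are also $O(h^{1/2})$. So \eqref{e:ideal} and \eqref{e:slice} give, for all derivatives tangent to $S_r$,
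$$\|(hD)^\alpha w\|_{L^2}^2+h^{-1}\|G_0(hD_n)(hD)^\alpha w\|_{L^2}^2\ll\mc M_r .$$
Because $G_0$ is monic, $|G_0(\xi_n)|$ is at least the $d$-th power of the distance from $\xi_n$ to its nearest root. Fourier inversion and Cauchy--Schwarz now yield
$$|\Psi(0)|^2\ll\mc M_r\,h^{-m}\int_{\R^m}\frac{\langle\xi\rangle^{-2m}\,d\xi}{1+h^{-1}G_0(\xi_n)^2}\ll\mc M_r\,h^{-m+\frac1{2d}} .$$

\emph{Step 3: the weights.} We have $b_1\cdots b_r=\prod_iq_i^{n_i}$, where $n_i$ is the number of $l\leq r$ with $l\leq i\leq2l-2$. Thus $n_1=0$. For $2\leq i\leq n-1$ and $n\geq4$,
$$2n_i\leq\min(i,2r-i)\leq r\leq n-2\leq(i-1)(n-i).$$
Also $\Theta/d_-=\prod_iy_i^{(i-1)(n-i)}$ and $\sum_i(i-1)(n-i)=2c(n)$. Since $y_i\leq\tau$,
\begin{align*}
|W_\mu(y)|^2&\ll\tau^{m-\frac1{2d}}(T/\tau)^A\prod_iy_i^{(i-1)(n-i)}(\tau/y_i)^{2n_i}\\
&\leq\tau^{2c(n)+m-\frac1{2d}}(T/\tau)^A .
\end{align*}
This proves \eqref{e:upper} with $\eta_n=1/(4d)$.
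\end{proof}

\subsection{A caustic of corank $m$}
Identify $T^*\fa$ with $\fa\times\fa$, and take $q_i=e^{2(x_i-x_{i+1})}$. For $\nu\in\fa$ with distinct entries, let $\Lambda_\nu$ be the set of $(x,\xi)$ such that $J$ has spectrum $\nu$.

We use Moser's description \cite{Mo}. Let $v_j$ be a unit eigenvector of $J$ for $\nu_j$. The spectrum and the weights $v_j(1)^2$, which range over an open simplex, are global smooth coordinates on $T^*\fa$. So $\Lambda_\nu$ is a connected Lagrangian submanifold that depends smoothly on $\nu$. The Hamilton vector fields of $e_2,\dots,e_n$ form a commuting frame on it.

Let $\iota x=(-x_n,\dots,-x_1)$, and split $\fa=\fa_+\oplus\fa_-$ into the eigenspaces of $\iota$. Then $\dim\fa_+=m$. We write $\theta=(\xi_+,x_-)$. The base point in the next lemma is the classical persymmetric Jacobi matrix with spectrum $\nu$ (see \cite{dBG}).

\begin{lem}\label{l:caustic}
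There is a point of $\Lambda_\nu$ with $\theta=0$, depending smoothly on $\nu$, near which
$$\Lambda_\nu=\{x_+=-\partial_{\xi_+}S_\nu(\theta),\ \ \xi_-=\partial_{x_-}S_\nu(\theta)\}.$$
Here $S_\nu(\theta)=S^1_\nu(\theta)+O(|\theta|^3)$, with $S^1_\nu$ linear.
\end{lem}

\begin{proof}
Reversing the order of the sites of $J$ gives the map
$$\sigma(x_+,x_-,\xi_+,\xi_-)=(x_+,-x_-,-\xi_+,\xi_-),$$
which preserves $\Lambda_\nu$. The $(1,n)$ entry of $(\zeta-J)^{-1}$ is $\prod_i\sqrt{q_i}/\chi_J(\zeta)$. Taking residues,
$$v_j(1)v_j(n)=\prod_i\sqrt{q_i}\,\big/\,\chi_J'(\nu_j).$$
The functions $s_j=\log(|\chi_J'(\nu_j)|\,v_j(1)^2)$ identify $\Lambda_\nu$ with $\R^n/\R(1,\dots,1)$, and the last identity says that $\sigma$ acts by $s\mapsto-s$.

So $s=0$ is fixed by $\sigma$, which forces $\theta=0$ there. The tangent space of $\Lambda_\nu$ at this point lies in the $(-1)$-eigenspace $\{dx_+=0,\ d\xi_-=0\}$ of $d\sigma$, and equals it by dimension. Hence $\Lambda_\nu$ is locally a Lagrangian graph over $\theta$, and its generating function has zero Hessian at $0$.
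\end{proof}

\subsection{Proof of the lower bound}
\begin{proof}[Proof of \eqref{e:lower}]
As in \cite{TZ}, we bound an eigenfunction from below using its concentration over a singularity of the projection of its Lagrangian.

Let $h=1/T$ and $\nu=h\mu$. Translate $x\in\fa$ so that $q_i=e^{2(x_i-x_{i+1})}$, and put $\psi=T^{N/2}\Psi$. By Lemma \ref{l:moments}, $\psi$ is bounded in $L^2_{\rm loc}$, and $\|\psi\|_{L^2(\mc K)}\gg1$ for a fixed compact set $\mc K$. On compact sets, $|W_\mu|\asymp T^{c(n)}|\psi|$. This already proves \eqref{e:lower} for bounded $T$.

If \eqref{e:lower} fails, there is a sequence of regular $\mu$ with $h\to0$ along which
\begin{equation}\label{e:contra}
\sup_{\mc K'}|\psi|=o(h^{-m/6})\qquad\text{for every compact }\mc K'.
\end{equation}
Pass to a subsequence along which $\nu\to\nu^0$ and $\psi$ has a semiclassical measure $\mathfrak m$ \cite[Chapter 5]{Zw}. The entries of $\nu^0$ are distinct. By \eqref{e:casimir}, no mass escapes to infinity in $\xi$, so $\mathfrak m\neq0$. By \eqref{e:toda}, $\mathfrak m$ is supported on $\Lambda_{\nu^0}$ and is invariant under the commuting frame. As $\Lambda_{\nu^0}$ is connected, $\mathfrak m$ is a smooth, strictly positive density on it.

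Let $\mc V$ be a small fixed neighbourhood of the point of Lemma \ref{l:caustic} for $\nu^0$. Extend $S_\nu$ so that it is linear outside a fixed compact set. Let $\mc F$ be the unitary semiclassical Fourier transform in $x_+$, and put
$$A_j=\mc F^{-1}(hD_{\theta_j}-\partial_{\theta_j}S_\nu)\,\mc F .$$
The symbol of $A_j$ vanishes on $\Lambda_\nu\cap\mc V$, where the symbols of $P_2,\dots,P_n$ have independent differentials. So for any pseudodifferential operator $B$ microlocalized in $\mc V$,
$$A_jB=\sum_kC_kP_k+hB',$$
with $C_k$ and $B'$ again microlocalized in $\mc V$. (Throughout, $\psi$ is cut off outside a large compact set.) By induction,
$$\|A_{j_1}\cdots A_{j_p}B\psi\|_{L^2}=O(h^p)\qquad\text{for all }p .$$

Take $B=\chi_1(hD)\chi_2(x)$, with $\chi_1,\chi_2\in C_c^\infty$ and with symbol equal to one near the base point. Then
$$\mc FB\psi=e^{iS_\nu/h}\,b_h,$$
where $b_h$ is bounded in every Sobolev space. Along a further subsequence, $b_h\to b_0$ locally uniformly. Testing against functions of $\theta$ shows that $|b_0|^2d\theta=\mathfrak m$ near $\theta=0$. Hence $b_0(0)\neq0$.

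Fix $g\in C_c^\infty(\R^{n-1})$ with $\int g=1$. Let $\rho=\rho_0h^{1/3}$ and $g_h(\theta)=g(\theta/\rho)\,e^{iS^1_\nu(\theta)/h}$. By Lemma \ref{l:caustic},
$$\langle\mc FB\psi,g_h\rangle=\rho^{n-1}\big(b_0(0)+O(\rho_0^3)+o(1)\big).$$
For a small fixed $\rho_0$, this has modulus $\gg\rho^{n-1}$. On the other hand, scaling gives $\|\mc F^{-1}g_h\|_{L^1}\ll h^{m/2}\rho^{n-1-m}$. Since $\chi_1(hD)$ is uniformly bounded on $L^\infty$,
$$\|\chi_2\psi\|_\infty\gg\|B\psi\|_\infty\gg\rho^mh^{-m/2}\gg h^{-m/6}.$$
This contradicts \eqref{e:contra}.
\end{proof}

\section{Examples}

\subsection{Bessel functions}
For $n=2$, $\Lambda_\nu$ is the curve $\xi_1^2+q_1=\nu_1^2$, and the point of Lemma \ref{l:caustic} is its turning point. The bound \eqref{e:lower} is the familiar Airy peak $T^{1/6}$ of the normalized $K$-Bessel function.

\subsection{The case $n=4$}
Here $E_1=0$. Put $s=\xi_3+\xi_4$ and $p=\xi_3\xi_4-q_3$. Modulo $\mc I$, the identity \eqref{e:HL} for $l=2$ reads
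$$q_2(\xi_2+2\xi_3+\xi_4)=-s^3+2sp-E_2s+E_3 .$$
This is the one non-trivial evolution equation used in Theorem \ref{t:global}. For regular $\mu$, Theorem \ref{t:whit} gives $T^{7/3}\ll\|W_\mu\|_\infty\ll T^{3-\eta_4}$.

\subsection{The case $n=5$}
The exponent in \eqref{e:BT} equals Sarnak's exponent $5/2$. Corollary \ref{c:lower} gives $\|\phi\|_\infty\gg\lambda^{8/3-\e}\|\phi\|_2$ for regular $\mu$. So on $X_5$ Sarnak's bound itself fails by a power.

\appendix
\section{Uniformity in the height}

\begin{prop}\label{p:hecke}
For each $n$ there are $\kappa>0$ and a compact set $\Omega\subset X_n$ such that every Hecke--Maass cusp form satisfies
$$|\phi(z)|\ll Y^\kappa\sup_\Omega|\phi|,\qquad z\in\mathfrak S .$$
\end{prop}

\begin{proof}
Let $H(ua)=\log a\in\fa$ and $M(s)=\sup\{|\phi(z)|:\ |H(z)|\leq s\}$. The set $\{|H|\leq s\}$ is compact modulo $U(\Z)$.

We first note that $M(s)$ is attained at a point with all $y_i\geq\sqrt3/2$. Indeed, the $\Gamma$-orbit of a maximizer meets $\{|H|\leq s\}$ in finitely many points modulo $U(\Z)$. Choose one with $\Theta(y)$ largest, and arrange that $|u_{i,i+1}|\leq1/2$ for all $i$. Suppose some $y_i<\sqrt3/2$. The inversion in the $i$-th copy of $\mathrm{SL}_2(\Z)$ replaces $y_i$ by a number in $(y_i,1/y_i]$, and it fixes $H_i+H_{i+1}$ and the other $H_j$. So it increases $\Theta$ without increasing $|H|$, a contradiction.

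Let $z$ be such a point, write $H=H(z)$, and choose $i$ with $y_i=Y$. Then $\log y_i\geq c|H|-C$. Here and below, $c$ and $C$ are positive and depend only on $n$.

Let $\gamma_0=\mathrm{diag}(2,\dots,2,1,\dots,1)$, with $i$ entries equal to $2$. The cosets in $\Gamma\backslash\Gamma\gamma_0\Gamma$ correspond to the subspaces of $\mathbb F_2^n$ of dimension $n-i$. Row echelon form gives upper triangular representatives $\gamma$, whose diagonal entries equal $2$ on a set $I(\gamma)$ of size $i$ and $1$ elsewhere. Only $\gamma_0$ has $I(\gamma)=I_0:=\{1,\dots,i\}$.

With $z'=\gamma_0^{-1}z$, the Hecke relation reads
$$\phi(z)=\lambda_0\,\phi(z')-\sum_{\gamma\neq\gamma_0}\phi(\gamma z').$$
The eigenvalue $\lambda_0$ is at most the number of cosets in modulus, because $\phi$ is bounded. The points on the right have Iwasawa projection $H-v$, where
$$v=\log2\cdot\big(\mathbf 1_{I_0}-\tfrac in\mathbf 1\big)\qquad\text{or}\qquad v=\log2\cdot\big(\mathbf 1_{I_0}-\mathbf 1_{I(\gamma)}\big).$$
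In either case the partial sums $v_1+\dots+v_k$ are non-negative, and the $i$-th is at least $\frac12\log2$. Hence
$$\langle H,v\rangle=\sum_k(v_1+\dots+v_k)\log y_k\geq c|H|-C .$$
It follows that $|H-v|\leq|H|-c$ once $|H|$ is large.

Thus $M(s)\leq CM(s-c)$ for all $s\geq s_0(n)$, and iteration gives $M(s)\ll e^{Cs}M(s_0)$. Since $|H|\ll\log(2Y)$ on $\mathfrak S$, the proposition follows.
\end{proof}

\begin{thebibliography}{BHM20}

\bibitem[BHM19]{BHM19} V. Blomer, G. Harcos and P. Maga, \emph{On the global sup-norm of $\GL(3)$ cusp forms}, Israel J. Math. 229 (2019); arXiv:1706.02771.

\bibitem[BHM20]{BHM20} V. Blomer, G. Harcos and P. Maga, \emph{Analytic properties of spherical cusp forms on $\GL(n)$}, J. Anal. Math. 140 (2020); arXiv:1712.05065.

\bibitem[BM16]{BM} V. Blomer and P. Maga, \emph{Subconvexity for sup-norms of cusp forms on $\mathrm{PGL}(n)$}, Selecta Math. 22 (2016).

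\bibitem[BP16]{BP} V. Blomer and A. Pohl, \emph{The sup-norm problem on the Siegel modular space of rank two}, Amer. J. Math. 138 (2016).

\bibitem[Bo69]{Bo} A. Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann, 1969.

\bibitem[BT20]{BT} F. Brumley and N. Templier, \emph{Large values of cusp forms on $\GL_n$}, Selecta Math. 26 (2020); arXiv:1411.4317.

\bibitem[dBG78]{dBG} C. de Boor and G. H. Golub, \emph{The numerically stable reconstruction of a Jacobi matrix from spectral data}, Linear Algebra Appl. 21 (1978).

\bibitem[Du84]{Du} J. J. Duistermaat, \emph{On the similarity between the Iwasawa projection and the diagonal part}, M\'em. Soc. Math. France 15 (1984).

\bibitem[FT26]{FT} G. Felber and D. T\'oth, \emph{Bounds on Whittaker functions for $\GL(n)$}, arXiv:2609.06501.

\bibitem[GT20]{GT} J. Galkowski and J. A. Toth, \emph{Pointwise bounds for joint eigenfunctions of quantum completely integrable systems}, Comm. Math. Phys. 375 (2020).

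\bibitem[Go06]{Go} D. Goldfeld, \emph{Automorphic forms and $L$-functions for the group $\GL(n,\R)$}, Cambridge University Press, 2006.

\bibitem[He84]{He} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem[Ho79]{Ho} H. Hochstadt, \emph{On the construction of a Jacobi matrix from mixed given data}, Linear Algebra Appl. 28 (1979).

\bibitem[IS95]{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).

\bibitem[KL99]{KL} S. Kharchev and D. Lebedev, \emph{Integral representation for the eigenfunctions of quantum periodic Toda chain}, Lett. Math. Phys. 50 (1999); arXiv:hep-th/9910265.

\bibitem[Ko79]{Ko} B. Kostant, \emph{Quantization and representation theory}, in Representation theory of Lie groups, London Math. Soc. Lecture Note Ser. 34, 1979.

\bibitem[Li10]{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).

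\bibitem[Ma16]{Ma} S. Marshall, \emph{$L^p$ norms of higher rank eigenfunctions and bounds for spherical functions}, J. Eur. Math. Soc. 18 (2016).

\bibitem[Mo75]{Mo} J. Moser, \emph{Finitely many mass points on the line under the influence of an exponential potential---an integrable system}, Lecture Notes in Physics 38, Springer, 1975.

\bibitem[RW03]{RW} D. Ramakrishnan and S. Wang, \emph{On the exceptional zeros of Rankin--Selberg $L$-functions}, Compositio Math. 135 (2003).

\bibitem[Sa04]{Sa} P. Sarnak, \emph{Letter to Morawetz}, 2004.

\bibitem[St02]{St} E. Stade, \emph{Archimedean $L$-factors on $\GL(n)\times\GL(n)$ and generalized Barnes integrals}, Israel J. Math. 127 (2002).

\bibitem[TZ03]{TZ} J. A. Toth and S. Zelditch, \emph{$L^p$ norms of eigenfunctions in the completely integrable case}, Ann. Henri Poincar\'e 4 (2003).

\bibitem[Zw12]{Zw} M. Zworski, \emph{Semiclassical analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

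\end{thebibliography}
\end{document}
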